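\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\Red}{{\mathcal{R}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Sharp Hardy-type inequalities and the Dirichlet problem]
{Sharp Hardy-type inequalities, rectifiability and the $L^p$ Dirichlet problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\RR^N$ be an arbitrary bounded domain, and $\delta$ the
distance to $\pa\Omega$. We prove that if Hardy's inequality holds in $\Omega$
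with the constant of the half-space, then harmonic measure is carried by a
rectifiable set and has a square-integrable density. No weaker constant has
this property. For corkscrew domains with Ahlfors regular boundary, we obtain
an equivalence valid for all exponents: the Dirichlet problem is solvable in
$L^p$ if and only if
$\int\phi^2\Delta d\leq 4(1-1/p)\int d|\nabla\phi|^2$ for some function $d$
comparable to $\delta$ and all test functions $\phi$. A min-max formula for the
critical exponent of the Dirichlet problem follows. Both results rest on a
factorization of such weights $d$ in terms of two superharmonic functions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Hardy's inequality with the sharp constant}

Consider a bounded domain $\Omega\subset\RR^N$, $N\geq2$, and write
$\delta(x)=\dist(x,\pa\Omega)$. Hardy's inequality
\begin{equation}\label{eq:hardy}
\|v/\delta\|_{L^2(\Omega)}\leq H\|\nabla v\|_{L^2(\Omega)},
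\qquad v\in H^1_0(\Omega),
\end{equation}
is often used as a substitute for boundary regularity. Thus, it is the only
assumption on the boundary in Kichenassamy's Hardy--Trudinger inequality, and
$H$ enters his bound on the maximal solution of Liouville's equation \cite{K}.

The best constant is $H=2$ for a half-space, and is at least $2$ if $\pa\Omega$
has a tangent plane at some point \cite{D1,MMP}. Much work has gone into
finding the domains for which $H=2$; see the survey \cite{Ba}. They include
convex domains, domains with $\Delta\delta\leq0$ \cite{BFT}, spherical shells
if $N\geq3$ \cite{MMP}, plane sectors of angle up to about $1.546\pi$
\cite{D1,BT}, and domains with large exterior balls \cite{Av}. Brezis and
Marcus \cite{BM} showed that every $C^2$ domain satisfies, for some
$\lambda>0$, the weaker inequality
\begin{equation}\label{eq:BM}
\frac14\int_\Omega\frac{v^2}{\delta^2}\leq\int_\Omega|\nabla v|^2
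+\lambda\int_\Omega v^2,\qquad v\in H^1_0(\Omega).
\end{equation}
All these conditions are sufficient ones. The necessary conditions that we know
of concern the size of the boundary, measured by capacity \cite{An} or by
dimension \cite{D3}. Our first result shows that the sharp constant forces
regularity.\footnote{We write $\omega^x$ for harmonic measure with pole $x$,
and $\HH^{N-1}$ for Hausdorff measure. A set is rectifiable if countably many
Lipschitz graphs cover it up to an $\HH^{N-1}$-null set. Integrals are taken
with respect to $dx$ unless another measure is shown.}

\begin{theorem}\label{th:rect}
Let $\Omega\subset\RR^N$ be a bounded domain in which \eqref{eq:hardy} holds
with $H=2$ or, more generally, in which \eqref{eq:BM} holds. Then there is a
rectifiable Borel set $E\subset\pa\Omega$ such that, for every $x\in\Omega$,
\[
\omega^x=k^x\,\HH^{N-1}|_E\quad\text{with}\quad
\int_E(k^x)^2\,d\HH^{N-1}<\infty .
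\]
\end{theorem}

\begin{remark}
Nothing is assumed about $\pa\Omega$, not even that its measure is
$\sigma$-finite. In particular, \eqref{eq:BM} fails for every $\lambda$ if
$\pa\Omega$ is purely unrectifiable, as is the von Koch curve.
\end{remark}

\begin{remark}\label{rem:sharp}
The value $2$ is the exact threshold. For every $H>2$ and $N\geq2$, there is a
bounded domain satisfying \eqref{eq:hardy} whose harmonic measure is not
absolutely continuous with respect to $\HH^{N-1}$; see \S\ref{ssec:plane}.
\end{remark}

\subsection{A variational principle for the Dirichlet problem}

The converse of Th.~\ref{th:rect} fails for a polygon with a large re-entrant
angle. We shall see that this is only due to the choice of $\delta$ among the
functions comparable to it.

Call $d>0$ a \emph{weight} if $\ln d\in H^1_{\rm loc}\cap L^\infty_{\rm
loc}(\Omega)$, and a \emph{regularized distance} if in addition
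$d\approx\delta$, that is, $C^{-1}\delta\leq d\leq C\delta$ for some $C$.
Throughout, $1<p<\infty$ and $q=p/(p-1)$. Consider the inequality
\begin{equation}\tag{$H_p$}
\int_\Omega\phi^2\Delta d\leq\frac4q\int_\Omega d\,|\nabla\phi|^2,
\qquad\phi\in C^\infty_c(\Omega),
\end{equation}
where the left-hand side means $-\int\nabla d\cdot\nabla(\phi^2)$. The
substitution $v=d^{1/2}\phi$ turns $(H_2)$ into
\begin{equation}\label{eq:hardyd}
\|v\,\nabla d/d\|_{L^2(\Omega)}\leq2\|\nabla v\|_{L^2(\Omega)},
\qquad v\in H^1_0(\Omega).
\end{equation}
For $d=\delta$, this is \eqref{eq:hardy} with $H=2$. Define
\[
\kappa(\Omega):=\inf_{d\approx\delta}\ \sup_{\phi\in
C_c^\infty(\Omega)\setminus\{0\}}\
\frac{\int_\Omega\phi^2\Delta d}{\int_\Omega d\,|\nabla\phi|^2}\in[0,\infty].
\]

We now place ourselves in the usual setting of the $L^p$ theory of the
Dirichlet problem. Let $\sigma=\HH^{N-1}|_{\pa\Omega}$ and
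$\Delta(\xi,r)=\pa\Omega\cap B(\xi,r)$. Assume that, uniformly for
$\xi\in\pa\Omega$ and $0<r<\diam\Omega$,
\begin{enumerate}
\item[(G1)] $\sigma(\Delta(\xi,r))\approx r^{N-1}$ (Ahlfors regularity);
\item[(G2)] $\Omega\cap B(\xi,r)$ contains a ``corkscrew point'' $x$, with
$\delta(x)\geq cr$.
\end{enumerate}
Let $Pf(x)=\int f\,d\omega^x$, and let
$\phi^*(\xi)=\sup\{|\phi(x)|:x\in\Omega,\ |x-\xi|<4\delta(x)\}$ be the
nontangential maximal function, with $\sup\emptyset=0$. The Dirichlet problem
is solvable in $L^p$ if
\begin{equation}\tag{$D_p$}
\|(Pf)^*\|_{L^p(\sigma)}\leq C\|f\|_{L^p(\sigma)},\qquad f\in C(\pa\Omega).
\end{equation}
Dahlberg \cite{Da} proved $(D_2)$ for Lipschitz domains. Azzam, Hofmann,
Martell, Mourgoglou and Tolsa \cite{AHMMT} characterized the domains in which
$(D_p)$ holds for \emph{some} $p$, by uniform rectifiability and a connectivity
condition. Our second result determines for \emph{which} $p$ it holds.

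\begin{theorem}\label{th:dir}
Let $\Omega\subset\RR^N$ be a bounded domain satisfying {\rm(G1--2)}, and
$1<p<\infty$. The following are equivalent:
\begin{enumerate}
\item[(i)] $(D_p)$ holds;
\item[(ii)] some regularized distance satisfies $(H_p)$;
\item[(iii)] $u\approx\delta\,h^{p-1}$ for two positive superharmonic functions
$u$ and $h$;
\item[(iv)] $\kappa(\Omega)<4(1-1/p)$.
\end{enumerate}
In {\rm(ii)}, one may take $d\in C^1(\Omega)$ with bounded gradient.
\end{theorem}

Thus, the domains of \cite{AHMMT} are those with $\kappa(\Omega)<4$, and their
range of solvability is exactly $p>4/(4-\kappa(\Omega))$. The case $p=2$ reads
as follows.

\begin{corollary}\label{cor:L2}
Under {\rm(G1--2)}, the Dirichlet problem is solvable in $L^2$ if and only if
the sharp Hardy inequality \eqref{eq:hardyd} holds for some regularized
distance. In particular:
\begin{enumerate}
\item[(a)] inequality \eqref{eq:BM} implies $(D_2)$ and, for $N\geq3$, the
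uniform rectifiability of $\pa\Omega$;
\item[(b)] every bounded Lipschitz domain satisfies \eqref{eq:hardyd} for some
$C^1$ function $d\approx\delta$ with bounded gradient.
\end{enumerate}
\end{corollary}

By contrast, the best constant in \eqref{eq:hardy} can be arbitrarily large
for Lipschitz domains \cite{D1}.

Finally, let $u_\Omega$ be the maximal solution of Liouville's equation
$-\Delta u+4e^{2u}=0$. On smooth plane domains, $u_\Omega+\ln(2\delta)$
vanishes at the boundary, and the renormalized energy of \cite{K} is built on
this expansion. Its first term survives almost everywhere without smoothness.

\begin{corollary}\label{cor:liouville}
Let $\Omega\subset\RR^2$ be bounded and simply connected, with
$\kappa(\Omega)<4$; this is the case if \eqref{eq:BM} holds. Then
$u_\Omega+\ln(2\delta)\to0$ along almost every hyperbolic geodesic ray issued
from a given point.
\end{corollary}

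\subsection{Organization of the paper}

Section \ref{sec:fact} contains the main tool, a description of all weights
satisfying $(H_p)$ in any domain (Th.~\ref{th:fact}). Section \ref{sec:hm}
treats harmonic measure in arbitrary domains, and proves Th.~\ref{th:rect} and
Cor.~\ref{cor:liouville}. Section \ref{sec:dir} proves Th.~\ref{th:dir} and
Cor.~\ref{cor:L2}. The concluding remarks explain the origin of $(H_p)$ and
what is left open. For classical potential theory and its relation to Brownian
motion, we refer to \cite{Do}.

\section{Factorization of weights}
\label{sec:fact}

\subsection{A converse to the supersolution construction}

\begin{theorem}\label{th:fact}
Let $\Omega\subset\RR^N$ be any domain, and $1<p<\infty$.
\begin{enumerate}
\item[(a)] If $u$ and $h$ are positive, locally bounded and superharmonic, then
$d=uh^{1-p}$ satisfies $(H_p)$.
\item[(b)] If a weight $d$ satisfies $(H_p)$, there are positive superharmonic
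functions $u$ and $h$ such that
\[
e^{-p/2}\,d\leq u\,h^{1-p}\leq e^{p/2}\,d\quad\text{a.e.\ in }\Omega.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $p=2$, part (a) is the supersolution construction of Devyver, Fraas and
Pinchover \cite{DFP}. Powers of superharmonic functions also serve as $L^p$
weights in \cite{Se}. The new point is (b), whose form recalls Jones'
factorization of $A_p$ weights \cite{J}.
\end{remark}

\subsection{Proof of Theorem \ref{th:fact}}

Set
\[
L[\phi]=\frac4q\,d\,|\nabla\phi|^2+\nabla d\cdot\nabla(\phi^2).
\]
Inequality $(H_p)$ states that $\int L[\phi]\geq0$. By mollification, it
extends to bounded $H^1$ functions with compact support in $\Omega$.

In case (a), $u$ and $h$ belong to $H^1_{\rm loc}$, and expanding both sides
gives
\[
L[\phi]=\nabla u\cdot\nabla(\phi^2h^{1-p})
+(p-1)\nabla h\cdot\nabla(\phi^2uh^{-p})
+\frac dq\Big|2\nabla\phi-p\phi\frac{\nabla h}{h}\Big|^2 .
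\]
Each term has a nonnegative integral. We turn to (b).

{\bf Step 1: An integral inequality.} Let $D\Subset\Omega$ be a smooth domain.
Let $u,h\in C^1(\overline D)$ have bounded Laplacians and be comparable to
$\dist(\cdot,\pa D)$. Put
\[
t=\ln(d\,h^{p-1}/u),\qquad \phi=(uh/d)^{1/2},\qquad
a=\nabla u/u,\qquad b=\nabla h/h.
\]
Then $\nabla\ln(\phi^2)=pb-\nabla t$ and $\nabla\ln d=a-(p-1)b+\nabla t$. Hence
$L[\phi]=uh\,(pb-\nabla t)\cdot(a+\nabla t/p)$, which may be written
\[
L[\phi]+\frac{uh}p|\nabla t|^2=
\nabla u\cdot\nabla\big[h(\tfrac p2-t)\big]
+\nabla h\cdot\nabla\big[u(\tfrac p2+t)\big].
\]
Since $t-\ln d$ is at most logarithmically singular on $\pa D$, with gradient
$O(1/\dist(\cdot,\pa D))$, the functions $ht$ and $ut$ belong to $H^1_0(D)$.
Also, $\phi\in H^1_0\cap L^\infty(D)$. Therefore, $(H_p)$ gives
\begin{equation}\label{eq:key}
\int_D(-\Delta u)\,h\,(\tfrac p2-t)+\int_D(-\Delta h)\,u\,(\tfrac p2+t)\geq0 .
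\end{equation}

{\bf Step 2: A penalized system.} Fix an integer $n\geq1$. Let
$\theta=e^{-p/2-1/n}$ and
\[
F_1=\big(\theta d\,|h|^{p-1}-|u|\big)_+,\qquad
F_2=\big((\theta|u|/d)^{q-1}-|h|\big)_+ .
\]
We claim that the system
\begin{equation}\label{eq:sys}
-\Delta u=s(1+nF_1),\quad-\Delta h=s(1+nF_2)\quad\text{in }D,
\qquad u=h=0\quad\text{on }\pa D,
\end{equation}
has a solution for $s=1$. It has the form $(u,h)=sT(u,h)$, where $T$ is
continuous and compact on $C(\overline D)^2$. By the Leray--Schauder theorem
\cite[Th.~11.3]{GT}, it suffices to bound the solutions uniformly for
$0<s\leq1$. In this step, constants may depend on $D$ and $n$.

By elliptic regularity and Hopf's lemma, Step 1 applies to any solution. We
have $t>\frac p2+\frac1n$ where $F_1>0$, and $t<-\frac p2-\frac1n$ where
$F_2>0$. Thus \eqref{eq:key} yields
\[
\int_D(F_1h+F_2u)\leq\int_D\big[h(\tfrac p2-t)+u(\tfrac p2+t)\big]
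\leq C\int_D(1+u+h)\ln(2+u+h).
\]
Let $m=\max(\|h\|_\infty,\|u\|_\infty^{q-1})$, and suppose that $m\to\infty$
along a sequence of solutions. Since $F_1\leq Ch^{p-1}$ and $F_2\leq
Cu^{q-1}$, we have $F_1^q\leq CF_1h$ and $F_2^p\leq CF_2u$. It follows that
\[
\int_D(F_1/m^{p-1})^q+(F_2/m)^p\leq Cm^{-p}(m+m^{p-1})\ln m\to0 .
\]
The functions $F_1/m^{p-1}$ and $F_2/m$ are uniformly bounded, so they tend to
$0$ in $L^N(D)$. By \eqref{eq:sys}, $u/m^{p-1}$ and $h/m$ tend to $0$
uniformly. This contradicts the definition of $m$, and proves the claim.

{\bf Step 3: Passage to the limit.} Exhaust $\Omega$ by an increasing sequence
of smooth domains $D_n$ containing a fixed ball $B_0$, and solve \eqref{eq:sys}
in $D_n$ with $s=1$. Replace the solution by $(u_n,h_n)=(u/m^{p-1},h/m)$, where
$m>0$ is now chosen so that $\int_{B_0}(u_n+h_n)=1$. By homogeneity,
\[
-\Delta u_n\geq nF_1(u_n,h_n),\qquad-\Delta h_n\geq nF_2(u_n,h_n).
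\]
By compactness of normalized positive superharmonic functions, a subsequence
converges in $L^1_{\rm loc}(\Omega)$ and a.e.\ to nonnegative superharmonic
functions $u$ and $h$, not both zero. For $0\leq\chi\in C^\infty_c(\Omega)$,
\[
\int\chi\,(F_1+F_2)(u_n,h_n)\leq\frac1n\int(u_n+h_n)|\Delta\chi|\to0 .
\]
By Fatou's lemma, $u\geq e^{-p/2}dh^{p-1}$ and $dh^{p-1}\geq e^{-p/2}u$ a.e.
Hence neither function vanishes identically, and both are positive. \qed

\subsection{Regularized distances}\label{ssec:whitney}

From now on, $\Omega$ is bounded, with Green's function $G$. Fix a Whitney
partition of $\Omega$ into half-open dyadic cubes $Q$, on which
$c\delta\leq\diam Q\leq\delta/10$. Let $m_Q$ be normalized Lebesgue measure on
$Q$, and
\[
g_Q=Gm_Q,\qquad G_{QR}=\int g_Q\,dm_R=G_{RQ}.
\]
The functions $g_Q$ are $C^1$, and
\begin{equation}\label{eq:gQ}
|\nabla g_Q|\leq C_N\,g_Q/\delta\ \text{ in }\Omega,\quad\text{so that}\quad
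g_Q\approx G_{QR}\ \text{ on }R.
\end{equation}
This is clear at $x$ if $g_Q$ is harmonic in $B(x,\delta(x)/10)$. Otherwise
$g_Q(x)\geq c\delta(x)^{2-N}$, and in $B(x,\delta(x))$, $g_Q$ is the sum of a
nonnegative harmonic function and a potential whose gradient at $x$ is
$O(\delta(x)^{1-N})$.

\begin{lemma}\label{lem:equiv}
In any bounded domain, statements {\rm(ii)} and {\rm(iii)} of
Th.~\ref{th:dir} are equivalent, and $d$ may be taken $C^1$ with bounded
gradient.
\end{lemma}
\begin{proof}
If (ii) holds, Th.~\ref{th:fact}(b) gives $u\approx\delta h^{p-1}$ a.e. This
holds everywhere, since a superharmonic function equals its essential lower
limit at each point.

Assume (iii). Write $u=G\mu+u_0$ with $u_0\geq0$ harmonic, and let $\tilde
u=\sum_Q\mu(Q)g_Q+u_0$. By \eqref{eq:gQ}, $\int G\mu\,dm_R=\int g_R\,d\mu
\approx\sum_Q\mu(Q)G_{QR}$. Hence, on each cube $R$, we have $\tilde
u\approx\int u\,dm_R\approx\inf_Ru$. Moreover, $\tilde u$ is $C^1$ and
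superharmonic, with $|\nabla\tilde u|\leq C\tilde u/\delta$. Define $\tilde h$
in the same way. Then $d=\tilde u\tilde h^{1-p}$ is comparable to $\delta$, has
bounded gradient, and satisfies $(H_p)$ by Th.~\ref{th:fact}(a).
\end{proof}

\begin{lemma}\label{lem:BM}
{\rm(a)} If \eqref{eq:BM} holds, some regularized distance satisfies
\eqref{eq:hardyd}.

{\rm(b)} If \eqref{eq:hardyd} holds with $\delta/\Lambda\leq d\leq\delta$, then
\eqref{eq:hardy} holds with $H=H(N,\Lambda)$.
\end{lemma}
\begin{proof}
(a) By \eqref{eq:BM} and Poincar\'e's inequality, $c\int
v^2/\delta^2\leq\int|\nabla v|^2$ for some $c\in(0,\frac18]$. Let
$\theta=\min\{\frac\pi2,\sqrt c\,\ln_+(\delta/\ep)\}$, with $\ep$ so small that
$8\lambda\ep^2\leq1$ and $8\lambda\delta^2\leq1$ wherever $\theta<\frac\pi2$.
Apply \eqref{eq:BM} to $v\cos\theta$, and the preceding inequality to
$v\sin\theta$. This gives
\[
\int|\nabla v|^2=\int|\nabla(v\cos\theta)|^2+|\nabla(v\sin\theta)|^2
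-v^2|\nabla\theta|^2\geq\int_{\delta<\ep}\Big(\frac1{4\delta^2}-\lambda\Big)v^2 .
\]
Take $d=\delta_\ep e^{-\delta_\ep/\ep}$, where $\delta_\ep=\min(\delta,\ep)$.
Then $|\nabla d/d|^2=(\delta^{-1}-\ep^{-1})_+^2$, which is at most
$\delta^{-2}-4\lambda$ for $\delta<\ep$.

(b) Let $x\in\Omega$, $\rho=\delta(x)$, $\tau=1/(16\Lambda)$ and
$B=B(x,(1-\tau)\rho)$. The function $\zeta=\min\{1,(2-4\Lambda d/\rho)_+\}$
vanishes on $B(x,\rho/2)$ and satisfies $|\nabla\zeta|\leq2|\nabla d|/d$. It
equals $1$ on a ball of radius $\tau\rho$ contained in $B$, next to a boundary
point nearest to $x$. Poincar\'e's inequality, applied first to $v\zeta$ and
then to $v$, gives
\[
\rho^{-2}\int_Bv^2\leq C\int_B|\nabla v|^2+v^2|\nabla d/d|^2 .
\]
Multiply by $\delta(x)^{-N}$, integrate in $x$, and use \eqref{eq:hardyd}.
\end{proof}

\section{Harmonic measure in arbitrary domains}
\label{sec:hm}

In this Section, $\Omega$ is any bounded domain. We study the upper density
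\[
\Theta^x(\xi)=\limsup_{r\to0}r^{1-N}\omega^x(B(\xi,r)).
\]
Extend $G(\cdot,x)$ by zero outside $\Omega$. Away from $x$, its distributional
Laplacian is $\omega^x$, and it agrees with a function in $H^1_0(\Omega)$.

\subsection{The density is finite}

Let $B_x=\overline B(x,\delta(x)/2)$ and $\gamma(x)=\max_{\pa B_x}G(\cdot,x)$.

\begin{lemma}\label{lem:upper}
If $u\approx\delta h^{p-1}$, with $u$ and $h$ positive and superharmonic, then
\[
\int(\Theta^x)^{q-1}\,d\omega^x\leq C\big(\gamma(x)/\delta(x)\big)^{q-1},
\]
with $C$ independent of $x$. In particular, $\omega^x\ll\HH^{N-1}$.
\end{lemma}
\begin{proof}
Let $X_t$ be Brownian motion, $\tau$ its exit time from $\Omega$, and
\[
Y=\limsup_{t\uparrow\tau}\frac{u(X_t)}{\delta(X_t)},\qquad
Z=\limsup_{t\uparrow\tau}\frac{G(X_t,x)}{\delta(X_t)} .
\]
We have $(u/\delta)^{q-1}\leq Ch$. By the supermartingale convergence theorem
and Fatou's lemma, $\EE^yY^{q-1}\leq Ch(y)$. The left-hand side is harmonic in
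$y$, by the strong Markov property. Let $u$ attain its minimum over $B_x$ at
$x'$. Harnack's inequality gives
\[
\EE^xY^{q-1}\leq Ch(x')\leq C\big(u(x')/\delta(x)\big)^{q-1}.
\]
By the maximum principle, $G(\cdot,x)\leq\gamma(x)u/u(x')$ outside $B_x$. Hence
$\EE^xZ^{q-1}\leq C(\gamma(x)/\delta(x))^{q-1}$. It now suffices to prove that,
for some $C_0=C_0(N)$ and all $\lambda>0$,
\begin{equation}\label{eq:distr}
\omega^x(\{\Theta^x>2C_0\lambda\})\leq2\,\PP^x(Z\geq\lambda).
\end{equation}

For $\ep<\delta(x)$, let $K_\ep=\{y\in\Omega:\delta(y)\leq\ep,\
G(y,x)\geq\lambda\delta(y)\}$. The law of $X_\tau$, restricted to the paths
that avoid $K_\ep$, has the form $f\omega^x$ with $0\leq f\leq1$. It is
dominated by the harmonic measure of $\Omega\setminus K_\ep$, whose Green's
function with pole $x$ is at most $\lambda\delta$ on $\{\delta\leq\ep\}$.
Testing the Laplacian of this Green's function against a cut-off function, we
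find
\[
\int_{B(\xi,r)}f\,d\omega^x\leq C_0\lambda r^{N-1}\qquad
\text{for }\xi\in\pa\Omega,\ 2r<\ep .
\]
By the Besicovitch differentiation theorem, $f\leq\frac12$ a.e.\ on
$\{\Theta^x>2C_0\lambda\}$. The measure of this set is therefore at most
$2\int(1-f)\,d\omega^x=2\,\PP^x(X\text{ visits }K_\ep\text{ before }\tau)$. A
path that visits every $K_\ep$ has $Z\geq\lambda$, so \eqref{eq:distr} follows
as $\ep\to0$.

The last assertion follows from the density theorem \cite[Th.~6.9]{Ma}.
\end{proof}

\subsection{The density is positive}

We must now exclude that harmonic measure is spread over a set of
non-$\sigma$-finite measure. Fix the pole $x$, and omit it from the notation.

\begin{lemma}\label{lem:lower}
Assume \eqref{eq:hardyd}, with $\delta/\Lambda\leq d\leq\delta$. Let
$\xi\in\pa\Omega$ and $8r<\delta(x)$. If $G\leq Ar^{2-N}\omega(B(\xi,r))$ on
$B(\xi,6r)$, then
\[
\omega\big(B(\xi,4r)\cap\{\Theta>0\}\big)\geq c\,\omega(B(\xi,r)),
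\qquad c=c(N,\Lambda,A)>0.
\]
\end{lemma}
\begin{proof}
After scaling, $\xi=0$ and $r=1$; write $B_\rho=B(0,\rho)$. Dividing $G$ and
$\omega$ by the same constant, we obtain a function $v$ with $\Delta v=\omega$
and $0\leq v\leq A$ in $B_6$, and $\omega(B_1)=1$. Note that $|\nabla v|\leq
Nv/\delta$ in $\Omega\cap B_3$. All constants below depend only on $N$,
$\Lambda$ and $A$.

{\bf Step 1: Boundary decay.} This step adapts the weighted estimates of
Davies \cite{D2}. We claim that
\begin{equation}\label{eq:decay}
\int_{B_3\cap\{\delta<\ep\}}\frac{v^2}{\delta^2}\leq C\ep\qquad
\text{for }0<\ep<\tfrac12 .
\end{equation}
Let $\zeta\in H^1_{\rm loc}(\Omega)$ be bounded and vanish outside $B_5$, with
$v\nabla\zeta\in L^2$. Then $v\zeta$ and $v\zeta^2$ lie in $H^1_0(\Omega)$, and
testing the equation with $v\zeta^2$ gives
\[
\int|\nabla(v\zeta)|^2=\int v^2|\nabla\zeta|^2 .
\]
First take for $\zeta$ a smooth cut-off. By \eqref{eq:hardyd} and Lemma
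\ref{lem:BM}(b),
\[
\int_{B_4}v^2(\delta^{-2}+|\nabla d/d|^2)\leq C.
\]
Next take $\zeta=\chi_0\max(d,\ep)^{-1/2}$, where $\chi_0\in C_c^\infty(B_4)$
equals $1$ on $B_3$, and apply \eqref{eq:hardyd} to $v\zeta$. On $\{d>\ep\}$,
the terms quadratic in $\nabla d$ cancel, because the constant is $2$. There
remains
\[
\frac1{4\ep}\int_{d\leq\ep}\chi_0^2v^2\Big|\frac{\nabla d}d\Big|^2
\leq C\int_{B_4}v^2\Big(\frac1d+\frac{|\nabla d|}{d^2}\Big)\leq C .
\]
Finally take $\zeta=\chi_0(1-d/\ep)_+$. The last two estimates give $\int
v^2|\nabla\zeta|^2\leq C\ep$ for $\ep<1$. Applying \eqref{eq:hardy} to
$v\zeta$ and replacing $\ep$ by $2\ep$, we obtain \eqref{eq:decay}.

{\bf Step 2: Level sets.} Fix $0\leq\psi\in C^\infty_c(1,2)$ with integral $1$.
For $t>0$, define $\Psi_t$ by $\Psi_t''(y)=t^{-1}\psi(y/t)$ and
$\Psi_t(0)=\Psi_t'(0)=0$. If $\varphi\in C_c^\infty(B_6)$, then
$\Psi_t'(v)\varphi\in H^1_0(\Omega)$. Hence, in $B_6$,
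\[
\omega_t:=\Delta(\Psi_t(v))=t^{-1}\psi(v/t)|\nabla v|^2\,dx .
\]
Since $0\leq\Psi_t(v)\leq A$, we have $\omega_t(B_3)\leq C$. Integration in $t$
gives, for all $T>0$,
\begin{equation}\label{eq:level}
\int_{B_3\cap\{v<T\}}|\nabla v|^2\leq CT .
\end{equation}
Fix $\chi\in C^\infty_c(B_3)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$.
Since $|\Psi_T(v)-v|\leq2T$, we have $\int\chi\,d\omega_T\geq1-CT$. On the
other hand, $B_3\cap\{|\nabla v|^2<cT\}$ has $\omega_T$-measure at most
$\frac14$ if $c$ is small. With $s=1-1/N$, it follows that, for small $T$,
\begin{equation}\label{eq:T}
\int\chi|\nabla v|^s\,d\omega_T\geq cT^{s/2}.
\end{equation}

{\bf Step 3: The gradient does not degenerate.} By the theorem of Stein and
Weiss \cite{SW}, $|\nabla v|^s$ is subharmonic in $\Omega\cap B_6$, since
$s\geq(N-2)/(N-1)$. What matters here is that $s<1$.

Let $\eta\in C_c^\infty(\Omega)$ vanish for $\delta<\ep$ and equal $1$ for
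$\delta>3\ep$, with $0\leq\eta\leq1$ and
$\ep|\nabla\eta|+\ep^2|\Delta\eta|\leq C$. Let $t=M\ep<T<1$ and
$\beta=\Psi_t-\Psi_T$. Then $0\leq\beta'\leq1$, $\beta'$ vanishes outside
$(t,2T)$, and $0\leq\beta(y)\leq\min(y,2T)$. The inequality $\int|\nabla
v|^s\Delta(\chi\eta\beta(v))\geq0$ gives
\[
\int\chi\eta|\nabla v|^s\,d\omega_T\leq\int\chi\eta|\nabla v|^s\,d\omega_t
+\int|\nabla v|^s\Big[2\beta'(v)|\nabla v||\nabla(\chi\eta)|
+\beta(v)|\Delta(\chi\eta)|\Big].
\]
In the last integral, the terms in which $\eta$ is not differentiated are at
most $CT^{(1+s)/2}$, by \eqref{eq:level} and H\"older's inequality. The others
are supported in the set $W=B_3\cap\{\ep\leq\delta\leq3\ep,\ v\geq M\ep\}$. By
\eqref{eq:decay}, they are at most
\[
\frac C\ep\int_W\Big(\frac v\ep\Big)^{1+s}\leq
\frac{CM^{s-1}}{\ep}\int_W\frac{v^2}{\delta^2}\leq CM^{s-1}.
\]
Fix $T$ small, and then $M$ large, so that these two errors add up to less than
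half of the lower bound in \eqref{eq:T}. Since $\eta\to1$ in $\Omega$, Fatou's
lemma gives
\[
\int\chi\eta|\nabla v|^s\,d\omega_t\geq c_1>0\quad\text{for all small }\ep .
\]
On the support of $\chi\eta\,\omega_t$, we have $\delta\geq\ep$ and
$v\leq2M\ep$. There, $|\nabla v|\leq2NM$, and $\omega_t$ has density at most
$C/\ep$. Since $\omega_t(B_3)\leq C$, there is $c_2>0$ such that the set
\[
S_\ep=\{y\in\Omega\cap B_3:\ \delta(y)\geq\ep,\ v(y)\leq2M\ep,\
|\nabla v(y)|\geq c_2\}
\]
has volume $|S_\ep|\geq c\,\ep$ for all small $\ep$.

{\bf Step 4: Conclusion.} Let $y\in S_\ep$ and $B'=B(y,R\ep)$, with
$R=1+4NM/c_2$. In $B'$, write $v=v_0-w$, where $v_0\geq0$ is harmonic and $w$
is the Green potential of $\omega$ relative to $B'$. Since $\delta(y)\geq\ep$,
$w$ is harmonic in $B(y,\ep)$ and $w(y)\leq C\ep^{2-N}\omega(B')$. The gradient
bound for nonnegative harmonic functions gives
\[
c_2\leq\frac{N(v(y)+w(y))}{R\ep}+\frac{Nw(y)}\ep
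\leq\frac{c_2}2+C\ep^{1-N}\omega(B').
\]
Thus $\omega(B(y,R\ep))\geq c\,\ep^{N-1}$. Let $E_\ep$ be the set of boundary
points at distance less than $R\ep$ from $S_\ep$. By Fubini's theorem,
\[
|B_{R\ep}|\,\omega(E_\ep)\geq\int_{S_\ep}\omega(B(y,R\ep))\,dy\geq c\,\ep^N .
\]
Hence $\omega(E_\ep)\geq c$. Moreover, $\omega(B(z,2R\ep))\geq c\,\ep^{N-1}$
for $z\in E_\ep$. The set $\limsup_jE_{1/j}$ therefore has measure at least
$c$, and is contained in $B_4\cap\{\Theta>0\}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:rect}}

By Lemma \ref{lem:BM}(a), some regularized distance satisfies
\eqref{eq:hardyd}, and this is all that we use. Lemmas \ref{lem:equiv} and
\ref{lem:upper}, with $p=q=2$, give $\int\Theta\,d\omega<\infty$.

Suppose that $F=\{\Theta=0\}$ has positive measure. Then $\omega$-almost every
$\xi\in F$ is a regular boundary point, is a density point of $F$, and
satisfies $\liminf_{r\to0} r^{-N}\omega(B(\xi,r))>0$. Fix such a point, and let
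\[
\vartheta(r)=r^{1-N}\omega(B(\xi,r)),\qquad
\bar\vartheta(r)=\sup_{\rho\leq r}\vartheta(\rho)<\infty .
\]
There are arbitrarily small $r$ with $\bar\vartheta(8r)\leq64\,\vartheta(r)$.
Otherwise, $\bar\vartheta(r)\leq\bar\vartheta(8r)/64$ for all small $r$, so
that $\vartheta(r)=O(r^2)$, whereas $\vartheta(r)\geq cr$.

Since $\xi$ is regular, Jensen's formula shows that the mean of $G$ on $\pa
B(\xi,\rho)$ is $c_N\int_0^\rho\vartheta$. For $r$ as above, subharmonicity
gives
\[
\sup_{B(\xi,6r)}G\leq C_Nr\,\bar\vartheta(8r)\leq64\,C_Nr^{2-N}\omega(B(\xi,r)).
\]
By Lemma \ref{lem:lower}, $\omega(B(\xi,4r)\setminus F)\geq
c\,\omega(B(\xi,r))\geq c'\omega(B(\xi,4r))$. This is impossible at a density
point of $F$.

Thus $\omega$ is carried by $E_0=\{0<\Theta<\infty\}$. By
\cite[Th.~6.9]{Ma}, $E_0$ has $\sigma$-finite $\HH^{N-1}$-measure, and
$\omega=k\,\HH^{N-1}|_{E_0}$ with $k\leq C\Theta$. Hence $\int
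k^2\,d\HH^{N-1}\leq C\int\Theta\,d\omega<\infty$.

We finally use \cite[Th.~1.1]{AHM}: in any domain of $\RR^N$, $N\geq2$, if
$\omega\ll\HH^{N-1}$ on a boundary set of finite $\HH^{N-1}$-measure, then
countably many Lipschitz graphs cover $\omega$-almost all of that set. This
gives a rectifiable set $E\subset E_0$ of full harmonic measure. By Harnack's
inequality, the same set serves for all poles. \qed

\subsection{Proof of Corollary \ref{cor:liouville} and Remark \ref{rem:sharp}}
\label{ssec:plane}

By Lemma \ref{lem:BM}(a), \eqref{eq:BM} implies $\kappa(\Omega)\leq2$. If
$\kappa(\Omega)<4$, Lemma \ref{lem:equiv} gives $u\approx\delta h^{p-1}$ for
some $p$. Let $f$ map the unit disk conformally onto $\Omega$, so that
\[
e^{-u_\Omega(f(z))}=(1-|z|^2)|f'(z)|\geq\delta(f(z)).
\]
Since $u(f(z))\geq c(1-|z|)$, we find $|f'|^{1-q}\leq C\,h\circ f$. The
circular means of $h\circ f$ are nonincreasing, so $1/f'$ lies in the Hardy
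class of exponent $q-1$. Therefore, $f'$ has a finite nonzero nontangential
limit at almost every $\zeta$ on the circle.

Let $z=r\zeta$, with $r\to1$. Integrating $f'$ along the radius, we obtain
$\delta(f(z))\leq(1+o(1))(1-r)|f'(z)|$. The opposite inequality holds because
the maps
\begin{equation}\label{eq:resc}
w\mapsto\frac{f(z+(1-|z|)w)-f(z)}{(1-|z|)f'(z)}
\end{equation}
tend to the identity, locally uniformly in the disk. Thus $2\delta
e^{u_\Omega}\to1$, which proves Cor.~\ref{cor:liouville}.

For Remark \ref{rem:sharp}, we use the classical example $\ln
f'(z)=\eta\sum_kz^{2^k}$. Since $(1-|z|)|f''/f'|\leq C\eta$, $f$ is bounded and
univalent for small $\eta>0$. As $\eta\to0$, the maps \eqref{eq:resc} tend to
the identity, uniformly in $z$. Given $H>2$, we therefore have
$\delta(f(z))\geq\frac2H(1-|z|)|f'(z)|$ for small $\eta$. The sharp Hardy
inequality in the disk then gives \eqref{eq:hardy} in the image $\Omega$ of
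$f$.

The lacunary series has no finite radial limits. By the theorems of Makarov and
Pommerenke \cite[Ch.~6]{Po}, when $f'$ has a finite nonzero angular limit
almost nowhere, harmonic measure is carried by a set of zero length. For
$N\geq3$, take $\Omega\times(0,1)^{N-2}$. It satisfies \eqref{eq:hardy}, as one
sees by adding the inequalities in the two factors, and its harmonic measure is
singular on the lateral boundary. \qed

\section{Variational characterization of $L^p$ solvability}
\label{sec:dir}

\subsection{Standard estimates}

We now assume (G1--2). Let $\Delta_x=\pa\Omega\cap B(x,4\delta(x))$, so that
$|\phi(x)|\leq\phi^*$ on $\Delta_x$. Write $\|\cdot\|_p$ for the norm of
$L^p(\sigma)$, and $\mathcal M$ for the Hardy--Littlewood maximal operator on
$\pa\Omega$. A measure $m$ on $\Omega$ is a Carleson measure, of norm at most
$K$, if $m(B(\xi,r))\leq Kr^{N-1}$ for all $\xi\in\pa\Omega$ and $r>0$. We use
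the following standard facts:
\begin{enumerate}
\item[(S1)] $\omega^y(\Delta(\xi,2r))\geq c$ for $y\in\Omega\cap B(\xi,r)$.
\item[(S2)] $\omega^x(\pa\Omega\setminus B(x,\rho))\leq
C(\delta(x)/\rho)^\alpha$, for some $\alpha>0$.
\item[(S3)] $\gamma(x)\leq C\delta(x)^{2-N}$, and $g_Q(y)\leq
C\delta(x)^{2-N}\omega^y(\Delta_x)$ for $x\in Q$, $y\in\Omega$.
\item[(S4)] $\int|\phi|\,dm\leq CK\int\phi^*\,d\sigma$ if $m$ has Carleson norm
at most $K$.
\end{enumerate}
Property (S1) is Bourgain's estimate, obtained by comparison with the Green
potential of $\sigma|_{\Delta(\xi,r)}$ in $B(\xi,2r)$. Iteration gives (S2),
and hence the regularity of all boundary points. Property (S3) follows from
(S1) and the maximum principle, and (S4) from Vitali's covering lemma.

\subsection{From the inequality to solvability}\label{ssec:suff}

Assume (ii). By Lemmas \ref{lem:equiv} and \ref{lem:upper},
$\omega^x=k^x\sigma$ with $k^x\leq C\Theta^x$. Using (S3), we obtain
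\begin{equation}\label{eq:kq}
\|k^x\|_q\leq C\delta(x)^{-a},\qquad a=(N-1)/p .
\end{equation}
We recall why this bound implies $(D_{p_0})$ for all $p_0$ close to $p$;
compare \cite{HL}.

Let $f\geq0$ be continuous and supported in $\Delta(\xi,r)$, with $\|f\|_p=1$.
The function $U=Pf$, extended by zero, is subharmonic outside $\overline
B(\xi,r)$, and $U\leq C\delta^{-a}$. By (G1), $\int_{\Omega\cap
B(\xi,3r)}\delta^{-1/2}\leq Cr^{N-1/2}$. The local maximum principle with
exponent $1/(2a)$ \cite[Th.~9.20]{GT} now gives $U\leq Cr^{-a}$ on $\pa
B(\xi,2r)$. By (S1), $U(x)\leq Cr^{-a}\omega^x(\Delta(\xi,5r))$ outside this
sphere. By duality,
\[
\Big(r^{1-N}\int_{\Delta(\xi,r)}(k^x)^q\,d\sigma\Big)^{1/q}
\leq Cr^{1-N}\int_{\Delta(\xi,5r)}k^x\,d\sigma
\qquad\text{if }2r\leq|x-\xi| .
\]
Gehring's lemma provides $q_1>q$ and $c_0>0$ such that, with $\rho=|x-\xi|$,
\[
\Big(\rho^{1-N}\int_{\Delta(\xi,c_0\rho)}(k^x)^{q_1}d\sigma\Big)^{1/q_1}
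\leq C\rho^{1-N}\omega^x(\Delta(\xi,\rho/2))
\leq C\rho^{1-N}\Big(\frac{\delta(x)}\rho\Big)^\alpha,
\]
where we used (S2). Apply H\"older's inequality on dyadic annuli centered at
$x$, and sum. We find $(Pf)^*\leq C(\mathcal M|f|^{p_1})^{1/p_1}$ for all
continuous $f$, where $p_1<p$ is conjugate to $q_1$. Thus $(D_{p_0})$ holds for
every $p_0>p_1$.

\subsection{A Carleson estimate}

In this subsection and the next, we assume $(D_p)$. Since
$|Pf(x)|^p\sigma(\Delta_x)\leq\|(Pf)^*\|_p^p$, we have $\omega^x=k^x\sigma$ and
\eqref{eq:kq} holds. By density, $(D_p)$ extends to all $f\in L^p(\sigma)$. We
need two published results, for $N\geq3$.
\begin{enumerate}
\item[(R1)] (Hofmann, Le, Martell and Nystr\"om \cite{HLMN}.) Assume (G1).
Suppose that, for some $q>1$, each $\Delta(\xi,r)$ has a corkscrew point $x$
with $\omega^x=k^x\sigma$ and
$\int_{\Delta(\xi,2r)}(k^x)^qd\sigma\leq Cr^{(N-1)(1-q)}$. Then $\pa\Omega$ is
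uniformly rectifiable.
\item[(R2)] (Hofmann, Martell and Mayboroda \cite{HMM}.) Let $\Sigma$ be
uniformly rectifiable, of dimension $N-1$, and $0\leq F\in L^1_{\rm
loc}(\RR^N\setminus\Sigma)$. Suppose that $F\dist(\cdot,\pa D)\,dx$ is a
Carleson measure in every bounded Lipschitz domain
$D\subset\RR^N\setminus\Sigma$, with norm controlled by the Lipschitz character
of $D$. Then $F\dist(\cdot,\Sigma)\,dx$ is a Carleson measure, with norm
depending only on this control and on $\Sigma$.
\end{enumerate}

\begin{lemma}\label{lem:carleson}
Let $V$ be superharmonic in $\Omega$, with $0\leq V\leq1$ and $F=-\Delta V$
locally bounded. Then $\delta F\,dx$ is a Carleson measure, with norm bounded
independently of $V$.
\end{lemma}
\begin{proof}
Let first $N\geq3$. By \eqref{eq:kq} and (R1), $\pa\Omega$ is uniformly
rectifiable. Extend $F$ by zero. By (R2), it suffices to treat a Lipschitz
domain $D\subset\Omega$, where the argument is classical \cite{Ke}. In this
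paragraph, all notation refers to $D$. For $\Delta=\Delta(\xi,r)$, with $r$
small compared to $\diam D$, set
\[
\mathcal A(\zeta)=\int_{|y-\zeta|<4\delta(y)<4r}\delta(y)^{2-N}F(y)\,dy,
\qquad\zeta\in\Delta .
\]
Take a corkscrew point $x$ at a fixed large multiple of the scale $r$. Then
$\omega^x(\Delta)\geq c$, and $\omega^x(\Delta_y)\leq C\delta(y)^{N-2}G(x,y)$
for the relevant $y$. Hence
\[
\int_\Delta\mathcal A\,d\omega^x\leq C\int G(x,y)F(y)\,dy\leq CV(x)\leq C .
\]
By Dahlberg's $A_\infty$ theorem \cite{Da}, the relative $\sigma$-measure of
$\{\mathcal A>\lambda\}$ in $\Delta$ tends to $0$ as $\lambda\to\infty$,
uniformly in $\Delta$. The John--Nirenberg lemma for Carleson measures
\cite[Part IV, \S1.2]{DS} bounds the $\sigma$-means of $\mathcal A$, and
Fubini's theorem gives the Carleson estimate for small radii. Large radii
follow by covering, since $\int_{B_y}F\leq C\delta(y)^{N-2}$.

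For $N=2$, consider $\Omega\times(0,\ell)$, with $\ell=10\diam\Omega$. It
satisfies (G1--2). Let $(x,z)$ be a corkscrew point at scale $r$. On the two
bases, its Poisson kernel is at most that of a half-space, hence at most
$Cr^{-2}$. The exit time of planar Brownian motion from $\Omega$ exceeds its
exit time $\tau_0$ from $B_x$, and $\tau_0$ is independent of the exit point on
$\pa\Omega$. On the lateral boundary, the kernel is therefore at most
$C\,\EE(\tau_0^{-1/2})\,k^x\leq Cr^{-1}k^x$. By \eqref{eq:kq}, (R1) applies to
the cylinder. We conclude by regarding $V$ as a function of three variables.
\end{proof}

\subsection{Superharmonic majorants}

For $\phi\geq0$ lower semicontinuous, let $\Red\phi$ be its least superharmonic
majorant, or $+\infty$ if there is none. The operator $\Red$ is monotone, and
commutes with increasing limits.

\begin{lemma}\label{lem:majorant}
There is a constant $K$ such that
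\[
\|(\Red\phi)^*\|_p\leq K\|\phi^*\|_p,\qquad
\big\|\big(\Red(\delta\phi)/\delta\big)^*\big\|_q\leq K\|\phi^*\|_q .
\]
\end{lemma}
\begin{proof}
By (S1), $\phi\leq CP(\phi^*)$. The first inequality thus follows from
$(D_p)$.

For the second, we may assume that $\phi$ is continuous, compactly supported
and nonzero. Let $\mathcal F$ be the finite family of Whitney cubes that meet
its support, and $a_Q=\sup_Q\delta\phi$. Call $\mu\in[0,\infty)^{\mathcal F}$
admissible if $\sum_RG_{QR}\mu_R\geq a_Q$ for all $Q\in\mathcal F$. Put
\[
u_\mu=\sum_R\mu_Rg_R,\qquad k_\mu=\sum_R\mu_R\int k^y\,dm_R(y).
\]
If $\mu$ is admissible, \eqref{eq:gQ} gives $\Red(\delta\phi)\leq Cu_\mu$. For
any Whitney cube $Q$ and $x\in Q$, \eqref{eq:gQ} and (S3) give
\[
u_\mu(x)\leq C\sum_R\mu_R\int g_Q\,dm_R
\leq C\delta(x)^{2-N}\int_{\Delta_x}k_\mu\,d\sigma .
\]
Thus $(u_\mu/\delta)^*\leq C\mathcal Mk_\mu$; estimates of this kind are
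familiar from the Poisson problem \cite{MPT}. It remains to find an admissible
$\mu$ with $\|k_\mu\|_q\leq C\|\phi^*\|_q$.

Let $\mu$ minimize $\|k_\mu\|_q$ on the polyhedron of admissible vectors. A
minimizer exists, since $\int k_\mu\,d\sigma=\sum_R\mu_R$. Let
$f=(k_\mu/\|k_\mu\|_q)^{q-1}$, so that $\|f\|_p=1$. The derivative of
$\|k_\mu\|_q$ with respect to $\mu_Q$ is $b_Q=\int Pf\,dm_Q>0$. The
Kuhn--Tucker conditions provide multipliers $\nu_Q\geq0$ such that
\[
\sum_RG_{QR}\nu_R\leq b_Q\quad(Q\in\mathcal F),\qquad
\|k_\mu\|_q=\sum_Qb_Q\mu_Q=\sum_Qa_Q\nu_Q .
\]
For $j\in\mathbb Z$, let $\mathcal F_j=\{Q\in\mathcal F:2^j<b_Q\leq2^{j+1}\}$.
By \eqref{eq:gQ}, the potential $\sum_{R\in\mathcal F_j}\nu_Rg_R$ is at most
$C2^j$ on the cubes of $\mathcal F_j$. By the maximum principle, it is at most
$C2^j$ everywhere.

Choose $x_Q\in Q$ with $a_Q\leq2\delta(x_Q)\phi(x_Q)$. By Lemma
\ref{lem:carleson}, the measure with mass $\nu_Q\delta(x_Q)$ at $x_Q$, for
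$Q\in\mathcal F_j$, has Carleson norm at most $C2^j$. By Harnack's inequality,
it is carried by $\{Pf>c2^j\}$. Apply (S4) to the product of $\phi$ and the
indicator function of this set, and sum over $j$:
\[
\sum_Qa_Q\nu_Q\leq C\sum_j2^j\int_{(Pf)^*>c2^j}\phi^*\,d\sigma
\leq C\int\phi^*(Pf)^*\,d\sigma\leq C\|\phi^*\|_q .
\]
The last inequality uses $(D_p)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:dir} and Corollary \ref{cor:L2}}

Lemma \ref{lem:equiv} gives (ii)$\Leftrightarrow$(iii) and the regularity of
$d$, and \S\ref{ssec:suff} gives (ii)$\Rightarrow$(i).

To prove (i)$\Rightarrow$(iii), we use a monotone version of Rubio de Francia's
iteration \cite{CJR}. Let $\ep=\frac12K^{-q}$, $h_0=1$, and
\[
u_j=\Red(\delta h_j^{p-1}),\qquad
h_{j+1}=1+\ep\,\Red\big((u_j/\delta)^{q-1}\big).
\]
Both sequences are nondecreasing. By Lemma \ref{lem:majorant},
\[
\|(u_j/\delta)^*\|_q\leq K\|h_j^*\|_p^{p-1},\qquad
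\|h_{j+1}^*\|_p\leq\sigma(\pa\Omega)^{1/p}+\tfrac12\|h_j^*\|_p .
\]
These norms stay bounded, so the sequences are locally bounded. Their limits
$u$ and $h$ are positive and superharmonic, with $u\geq\delta h^{p-1}$ and
$h\geq\ep(u/\delta)^{q-1}$. This is (iii).

Clearly, (iv) implies (ii). Conversely, (ii) implies $(D_{p_0})$ for some
$p_0<p$, by \S\ref{ssec:suff}. By what we have just proved, some regularized
distance then satisfies $(H_{p_0})$. Hence
$\kappa(\Omega)\leq4(1-1/p_0)<4(1-1/p)$. This proves Th.~\ref{th:dir}.

The first statement of Cor.~\ref{cor:L2} is the case $p=2$. Part (a) follows
from Lemma \ref{lem:BM}(a) and (R1), and part (b) from Dahlberg's theorem
\cite{Da}. \qed

\section{Concluding remarks}

The form of $(H_p)$ comes from the substitution $\phi=|g|^{p/2}$, which turns
it into
\[
\int_\Omega\nabla g\cdot\nabla\big(d\,|g|^{p-2}g\big)\geq0 .
\]
This says that the Laplacian is dissipative in $L^p(\Omega,d\,dx)$, a weighted
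version of the notion studied in \cite{CM}. A positive superharmonic function
$u$ makes the heat flow contractive in $L^1(u\,dx)$, and a second one, $h$,
makes it contractive for the norm $\|g/h\|_\infty$. Interpolation produces the
weight $uh^{1-p}$. Th.~\ref{th:fact} states that, up to a factor $e^{\pm p/2}$,
there are no other weights. For $d\approx\delta$, the function $h$ then
controls $G/\delta$, and so the Poisson kernel. This is how a constant in an
interior inequality comes to govern the fine structure of the boundary.

Two questions are not settled here. First, Th.~\ref{th:rect} is only a
necessary condition for $H=2$; the equivalence in Cor.~\ref{cor:L2} requires
the freedom to replace $\delta$ by a comparable function. Second, in an
arbitrary bounded domain, Lemma \ref{lem:upper} gives absolute continuity of
harmonic measure as soon as $\kappa(\Omega)<4$, but we have proved
rectifiability only under $(H_2)$. We do not know the largest range of $p$ in
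which $(H_p)$ implies it.

\end{document}
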